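\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\NP}{\mathrm{NP}}
\newcommand{\BPP}{\mathrm{BPP}}
\newcommand{\dem}{\mathcal{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hatG}{\widehat{G}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cov}{\mathsf{cov}}
\newcommand{\size}{\mathsf{size}}
\newcommand{\Inf}{\mathsf{Inf}}
\newcommand{\Gap}{\mathsf{Gap}}
\newcommand{\view}{\mathsf{view}}
\newcommand{\ans}{\mathsf{ans}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\Noise}{\mathsf{N}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Nearly Tight Hardness of Connectivity Problems\\ from Two-Prover-One-Round Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

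\begin{abstract}
Vertex-connectivity problems inherit their hardness from Two-Prover-One-Round Games (2P1R). How much of it survives depends on how the parameters of the game enter the connectivity $k$ and the number of demand pairs $\dem$. We give reductions that lose only a polylogarithmic factor in $k$ and nothing in $\dem$. The bounds in $k$ below assume $\NP\not\subseteq\BPP$, and the bounds in $\dem$ assume $\mathrm{P}\neq\NP$.
\begin{enumerate}
\item The rooted $k$-connectivity problem is hard to approximate within
\[
\left\{\begin{array}{ll}
k^{1-\epsilon} & \mbox{on undirected graphs,}\\
\Omega(k/\log^3k) & \mbox{on undirected graphs, under the Unique Games Conjecture,}\\
\dem-\epsilon & \mbox{on directed and on undirected graphs, for every fixed $\dem\geq2$.}
\end{array}\right.
\]
The ratios $O(k\log k)$ and $\dem$ are achievable, so the exponent of $k$ and the bound in $\dem$ are optimal. The previous bounds were $k^{1/5-\epsilon}$ (Minzer and Zheng, STOC 2024) and $\Omega(\dem/\log\dem)$ (Liao et al., ICALP 2022).
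\item The same three bounds hold for vertex-connectivity survivable network design, where the previous bounds were $k^{1/3-\epsilon}$ and $\Omega(\dem/\log\dem)$.
\item They also hold for the vertex-connectivity $k$-route cut problem, even with a single source. The previous bounds were $k^{1/3-\epsilon}$ and $\tilde\Omega(\dem^{1/2})$.
\end{enumerate}
\end{abstract}

\section{Introduction}

A Two-Prover-One-Round Game (2P1R), or {\em label cover} instance, has a soundness, an alphabet $L$ and a maximum degree $\Delta$. When the game is reduced to a connectivity problem, the soundness becomes the hardness gap, while $|L|$ and $\Delta$ determine the connectivity $k$ and the number of demand pairs $\dem$. Laekhanukit~\cite{Lae14} worked out this dependence and obtained hardness with explicit exponents for several problems. Since then the games have become nearly optimal, in degree by Manurangsi~\cite{Man19} and in alphabet by Minzer and Zheng~\cite{MZ24}. The resulting hardness in terms of $k$ has nevertheless stayed far from the algorithms.

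Rooted $k$-connectivity on undirected graphs is a good example. Nutov's algorithm~\cite{Nut12} has ratio $O(k\log k)$. The known reduction~\cite{CLNV14,Lae14} has $k=O(\Delta^3|L|+\Delta^4)$, and a gap of $g$ is obtained from games with $\Delta\approx g$ and $|L|\approx g^2$. This gives hardness $k^{1/5-\epsilon}$. We show that the correct exponent is $1$.

First, consider the parameter $k$. There are two losses to remove. One is that the degree multiplies the alphabet size in the bound on $k$. We build an undirected gadget in which the two are added, up to a logarithmic factor. The other is the relation $|L|\approx g^2$, which arises because two random lists of $\sqrt{|L|}$ labels are likely to meet. Our gadget can encode any monotone read-once formula, so we can ask $O(\log|L|)$ lists to share a label. The gap then becomes nearly linear in $|L|$.

Second, consider the parameter $\dem$. A formula of polynomial size can describe the entire strategy of a prover, and it needs only one terminal. We therefore use a game with $\dem$ provers. On a {\sc Yes}-instance the provers can share all their edges, and on a {\sc No}-instance they can share almost none.

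Several ingredients come from earlier work. Forcing paths by zero-cost padding goes back to Kortsarz, Krauthgamer and Lee~\cite{KKL04}; see also~\cite{CCK08,CLNV14}. Liao, Chen, Laekhanukit and Zhang~\cite{LCLZ22} used trees to save padding in directed graphs, and they let one terminal serve many constraints. Our sparsification follows~\cite{AKS11,Lae14}, with a union bound over lists as in~\cite{Man19}. Tests that compare many neighbors of one vertex are common in PCPs; see, e.g., \cite{MZ25}. Our long code test follows the framework of~\cite{KKMO07} and uses hypercontractivity at high noise, as does~\cite{MNT16}. The $\dem$-prover game is a variant of Feige's system~\cite{Fei98}. Our contribution is the undirected gadget for formulas and the families of formulas that we feed to it.

We study the following problems. In each, the input is a graph with non-negative edge costs.

\paragraph{The Rooted $k$-Connectivity Problem.}
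Given a root $r$ and terminals $T$, we seek a cheapest subgraph with $k$ openly disjoint $r,t$-paths for each $t\in T$. Here $\dem=|T|$, and taking one minimum-cost flow per terminal gives ratio $\dem$. For undirected graphs, the hardness in $k$ rose from $k^{\Omega(1)}$~\cite{CLNV14} to $k^{1/10-\epsilon}$~\cite{Lae14}, $\tilde\Omega(k^{1/7})$~\cite{Man19} and $k^{1/5-\epsilon}$~\cite{MZ24}. The hardness in $\dem$ rose from $\dem^{1/4-\epsilon}$~\cite{Lae14} to $\Omega(\dem/\log\dem)$, and to $\Omega(\dem)$ under the Strongish Planted Clique Hypothesis~\cite{LCLZ22}. For directed graphs, \cite{LCLZ22} proves hardness exponential in $k$, and we improve only the bound in $\dem$.

In the related {\em subset $k$-connectivity} problem, the graph is undirected and all $\dem=\binom{|T|}{2}$ pairs of terminals need $k$ openly disjoint paths. It inherits the hardness of the rooted problem, and it has an $O(k\log k)$-approximation when $|T|\geq k^2$~\cite{Lae11}.

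\paragraph{The Vertex-Connectivity Survivable Network Design Problem.}
In VC-SNDP, each of $\dem$ pairs asks for its own number, at most $k$, of openly disjoint paths. Ratio $\dem$ is again immediate, and Chuzhoy and Khanna~\cite{CK12} achieve $O(k^3\log|T|)$ on undirected graphs. The hardness $k^{\Omega(1)}$ of~\cite{CCK08} has been improved to $k^{1/3-\epsilon}$~\cite{Lae14,Man19,MZ24}. For this problem a polynomial gap in $k$ remains after our work.

\paragraph{The Vertex-Connectivity $k$-Route Cut Problem.}
In VC-$k$-RC~\cite{CMVZ16}, we delete a cheapest set of edges from an undirected graph so that none of $\dem$ given pairs keeps $k$ openly disjoint paths. The known bounds are $k^{1/3-\epsilon}$~\cite{MZ24} and $\tilde\Omega(\dem^{1/2})$~\cite{Man19}. With many sources the problem contains multicut, for which the Unique Games Conjecture (UGC) already excludes every constant ratio~\cite{CKKRS06}. Our bounds hold in the {\em single-source} case, where all pairs share a vertex.

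\medskip
We prove the following two theorems. Table~\ref{tab:results} compares them with earlier bounds.

\begin{theorem}\label{thm:k}
Let $\Pi$ be rooted $k$-connectivity, subset $k$-connectivity, VC-SNDP or single-source VC-$k$-RC, on undirected graphs. Suppose $\NP\not\subseteq\BPP$.
\begin{enumerate}
\item[(a)] For every $\epsilon>0$ and every sufficiently large constant $k$, $\Pi$ has no polynomial-time $k^{1-\epsilon}$-approximation.
\item[(b)] Under the UGC, there is an absolute constant $c>0$ such that, for every sufficiently large constant $k$, $\Pi$ has no polynomial-time $(ck/\log^3k)$-approximation.
\end{enumerate}
\end{theorem}

A proof of the UGC has recently appeared as a preprint~\cite{OAI26}. Granting it, the extra hypothesis in (b) can be dropped. Nothing else in this paper depends on the UGC.

\begin{theorem}\label{thm:D}
Fix $\epsilon>0$, and let $k$ be part of the input. For every fixed $\dem\geq2$, it is NP-hard to approximate rooted $k$-connectivity (directed or undirected), VC-SNDP and single-source VC-$k$-RC within $\dem-\epsilon$. For every fixed $|T|\geq3$, it is NP-hard to approximate subset $k$-connectivity within $\lfloor|T|^2/4\rfloor-\epsilon\geq\dem/2-\epsilon$.
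\end{theorem}

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|c|c|}
\hline
 & \multicolumn{2}{c|}{In terms of $k$} & \multicolumn{2}{c|}{In terms of $\dem$}\\
Problem & Before & Here & Before & Here\\
\hline
Rooted, directed & $\Omega(2^{k/2}/k)$ & -- & $\Omega(\dem/\log\dem)$ & $\dem-\epsilon$\\
Rooted, undirected & $k^{1/5-\epsilon}$ & $k^{1-\epsilon}$ & $\Omega(\dem/\log\dem)$ & $\dem-\epsilon$\\
Subset $k$-connectivity & $k^{1/5-\epsilon}$ & $k^{1-\epsilon}$ & $\tilde\Omega(\dem^{1/2})$ & $\dem/2-\epsilon$\\
VC-SNDP & $k^{1/3-\epsilon}$ & $k^{1-\epsilon}$ & $\Omega(\dem/\log\dem)$ & $\dem-\epsilon$\\
VC-$k$-RC & $k^{1/3-\epsilon}$ & $k^{1-\epsilon}$ & $\tilde\Omega(\dem^{1/2})$ & $\dem-\epsilon$\\
\hline
\end{tabular}
\caption{Hardness factors. Under the UGC, each entry $k^{1-\epsilon}$ becomes $\Omega(k/\log^3k)$.}
\label{tab:results}
\end{table}

\section{Preliminaries}

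Logarithms are to base $2$. Two $r,t$-paths are {\em openly disjoint} if they are distinct and share only $r$ and $t$. A minimization problem is {\em hard within $\alpha$} if a polynomial-time reduction maps a SAT formula to an instance and a number $B$, so that $\opt\leq B$ if the formula is satisfiable and $\opt>\alpha B$ otherwise. A randomized reduction may err with probability $1/3$.

\subsection{The Label Cover Problem}

An instance consists of a bipartite graph $G=(U,W,E)$ with arcs directed from $U$ to $W$, label sets $L_1,L_2$, and a map $\pi_e:L_1\to L_2$ for each arc $e$. Parallel arcs are allowed and serve as weights. There are no isolated vertices. A labeling $f_1:U\to L_1$, $f_2:W\to L_2$ {\em covers} $e=(u,w)$ if $\pi_e(f_1(u))=f_2(w)$. The {\em value} of the instance is the largest fraction of arcs covered by a labeling. A {\em random} $u\in U$ or $w\in W$ always means the corresponding end of a uniformly random arc.

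\begin{theorem}[\cite{AS98,ALMSS98,Raz98}]\label{thm:raz}
For every $\gamma>0$ there are fixed label sets for which it is NP-hard to distinguish value $1$ from value at most $\gamma$.
\end{theorem}

\begin{theorem}[Minzer and Zheng~\cite{MZ24}]\label{thm:mz}
For every $\epsilon>0$, every sufficiently large power of two $q$, and every $\delta>0$, it is NP-hard to distinguish value at least $1-\delta$ from value at most $q^{-(1-\epsilon)}$, on instances with $|L_1|,|L_2|\leq q$.
\end{theorem}

We use the fact that $\delta$ is chosen after $q$; this is the form stated in the abstract of~\cite{MZ24}. A {\em unique game} has $L_1=L_2=[R]$ and bijective constraints. The UGC~\cite{Kho02} says that for all $\delta,\gamma>0$ there is an $R$ for which it is NP-hard to distinguish unique games of value at least $1-\delta$ from those of value at most $\gamma$.

\subsection{The Read-Once Cover Problem}

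A {\em read-once formula} is built from variables by $\wedge$ and $\vee$, has no constants, and uses each variable at most once. For a set $S$ of variables, $\phi(S)\in\{0,1\}$ is the value of $\phi$ when exactly the variables of $S$ are true.

In the {\em read-once cover} problem we are given $M$ read-once formulas over a common set $X$ of variables, and we seek a smallest $S\subseteq X$ that satisfies them all. The instance has {\em length} $N$ if each formula has at most $N$ variables. It has {\em degree} $d\geq2$ if each formula shares a variable with at most $d$ formulas, counting itself.

\section{Relationships between Label Cover and Connectivity Problems}

All our reductions pass through read-once cover. The next theorem, proved in Appendices~\ref{app:rooted}--\ref{app:cut}, turns formulas into graphs.

\begin{theorem}\label{thm:reduction}
Take a read-once cover instance with $M$ formulas, length $N$ and degree $d$, and any integer
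\[
k\;\geq\;d+1+2N\,(2\lceil\log d\rceil+1).
\]
In time polynomial in $k$ and the input size, one can construct an instance with the same optimum of each of the following problems:
\begin{itemize}
\item rooted $k$-connectivity, on undirected or on directed graphs, with $M$ terminals;
\item VC-SNDP with $M$ demand pairs, each of requirement $k$;
\item subset $k$-connectivity with $M+1$ terminals;
\item single-source VC-$k$-RC with $M$ pairs.
\end{itemize}
If $M=\lfloor t^2/4\rfloor$, one can also construct an instance of subset $k'$-connectivity with the same optimum and only $t$ terminals, where $k'$ is polynomially bounded.
\end{theorem}

For comparison, in the minimum label cover problem an arc $e=(u,w)$ is the formula $\bigvee_b\big(x_{w,b}\wedge\bigvee_{a\in\pi_e^{-1}(b)}x_{u,a}\big)$. So Theorem~\ref{thm:reduction} replaces the bound $k=O(\Delta^3|L|+\Delta^4)$ by $k=O(\Delta+|L|\log\Delta)$. Sections~\ref{sec:modify} and~\ref{sec:demands} supply harder families of formulas, one for each parameter.

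\begin{theorem}\label{thm:sparse-hard}
Let $q$ be a power of two. Under randomized reductions, read-once cover with length $O(q\log q)$ and degree $O(q\log^2q)$ is hard within
\begin{enumerate}
\item[(a)] $q^{1-\epsilon}/128$, for every $\epsilon>0$ and all sufficiently large $q$;
\item[(b)] $2^{-19}q/\log q$, for all sufficiently large $q$, under the UGC.
\end{enumerate}
The constants in the $O(\cdot)$ notation are absolute.
\end{theorem}

\begin{theorem}\label{thm:few-hard}
For every fixed $M\geq2$ and $\epsilon>0$, read-once cover with $M$ formulas is hard within $M-\epsilon$ under deterministic reductions.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:k} and~\ref{thm:D}]
Theorem~\ref{thm:reduction} applies to the instances of Theorem~\ref{thm:sparse-hard} whenever $k\geq Cq\log^2q$, for an absolute constant $C$. Given $k$, let $q$ be the largest power of two that satisfies this inequality, so $q=\Theta(k/\log^2k)$. Part (a), used with $\epsilon/2$, gives a factor of at least $k^{1-\epsilon}$ for large $k$. Part (b) gives $\Omega(k/\log^3k)$. This proves Theorem~\ref{thm:k}.

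For Theorem~\ref{thm:D}, apply Theorem~\ref{thm:reduction} to Theorem~\ref{thm:few-hard} with $M=\dem$, or with $M=\lfloor|T|^2/4\rfloor$ for the subset problem.
\end{proof}

\section{Modifying the Label Cover Instance}\label{sec:modify}

This section proves Theorem~\ref{thm:sparse-hard}. We work with lists on the left side only. A {\em list labeling} is a pair $f_1:U\to2^{L_1}$, $f_2:W\to L_2$. It covers $e=(u,w)$ if $f_2(w)\in\pi_e(f_1(u))$. Let $\cov(f_1,f_2)$ be the fraction of arcs covered, and let $\size(f_1)=\E_u|f_1(u)|$. The problem $\Gap(q,s,g,\delta)$ is to distinguish the following cases, given an instance with $|L_1|,|L_2|\leq q$.
\begin{itemize}
\item {\sc Yes-Instance:} Some list labeling has $|f_1(u)|\leq s$ for all $u$, and $\cov(f_1,f_2)\geq1-\delta$.
\item {\sc No-Instance:} Every list labeling has $\cov(f_1,f_2)\leq1/8+\size(f_1)/g$.
\end{itemize}

\begin{lemma}\label{lem:sparse}
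Let $q\geq2$ be a power of two, $s\geq1$ and $0<g\leq q$. Put $m=\log q+3$ and $\delta=1/(320qm)$. If $\Gap(q,s,g,\delta)$ is NP-hard, then read-once cover with length $mq+1$ and degree $3200qm^2+1$ is hard within $g/(16s)$ under randomized reductions.
\end{lemma}

We first give two hard cases of $\Gap$, in Lemmas~\ref{lem:basic} and~\ref{lem:ug}, and then prove Lemma~\ref{lem:sparse}. Substituting these two cases into Lemma~\ref{lem:sparse} gives parts (a) and (b) of Theorem~\ref{thm:sparse-hard}.

\subsection{Basic Instance}

\begin{lemma}\label{lem:basic}
For every $\epsilon>0$, every sufficiently large power of two $q$ and every $\delta>0$, the problem $\Gap(q,1,q^{1-\epsilon}/8,\delta)$ is NP-hard.
\end{lemma}

\begin{proof}
Take the instance of Theorem~\ref{thm:mz}. The {\sc Yes} case is immediate. Suppose the value is at most $1/(8g)$, where $g=q^{1-\epsilon}/8$, and fix a list labeling. By Markov's inequality, at most a $\size(f_1)/g$ fraction of the arcs have a tail with more than $g$ labels. Now pick a random label from each non-empty list. A covered arc whose tail has at most $g$ labels stays covered with probability at least $1/g$. Hence such arcs form at most a $1/8$ fraction of $E$.
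\end{proof}

\subsection{A Stronger Instance from Unique Games}

\begin{lemma}\label{lem:ug}
Assume the UGC. For every power of two $q\geq32$ and every $\delta>0$, the problem $\Gap(q,\log q,2^{-15}q,\delta)$ is NP-hard.
\end{lemma}

We recall some notation; see~\cite{OD14}. Norms and inner products are taken under uniform measures. For $h:\Z_q^R\to\mathbb{R}$, let $\Inf_i(h)=\frac12\E(h(x)-h(x'))^2$, where $x'$ is $x$ with coordinate $i$ resampled. This is a convex function of $h$, and it does not grow when a $1$-Lipschitz map is applied to the values of $h$. If $\chi_\xi$ are the characters of $\Z_q^R$ and $|\xi|$ is the number of non-zero coordinates of $\xi$, then $\sum_i\Inf_i(h)=\sum_\xi|\xi|\,|\widehat h(\xi)|^2$. The noise operator $\Noise_\rho$ keeps each coordinate with probability $\rho$ and resamples it otherwise, so $\Noise_\rho\chi_\xi=\rho^{|\xi|}\chi_\xi$.

The next statement is the Majority Is Stablest theorem for product spaces~\cite[Theorem~4.4]{MOO10}. We have bounded the Gaussian stability in it by $\Gamma_\rho(\mu)\leq\mu^{2/(1+\rho)}$, which is a standard consequence of hypercontractivity~\cite{OD14}.

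\begin{theorem}[\cite{MOO10}]\label{thm:moo}
For all $q\geq2$, $\rho\in(0,1)$ and $\zeta>0$ there is $\tau>0$ such that, for every $R$ and every $h:\Z_q^R\to[0,1]$ with $\max_i\Inf_i(h)\leq\tau$, we have $\langle h,\Noise_\rho h\rangle\leq(\E h)^{2/(1+\rho)}+\zeta$.
\end{theorem}

Put $s=\log q$ and $\Omega=\Z_q^s$. Given $x\in\Z_q^R$, {\em hide $x$ in $z\in\Omega^R$} as follows. Independently for each $i$, write $x_i$ at a uniformly random position of the tuple $z_i$, and fill the other $s-1$ positions uniformly. If $x$ is uniform, then $z$ is uniform and $x_i$ is the entry of $z_i$ at an independent uniform position.

Define $(\K\alpha)(x)=\E[\alpha(z)\mid x]$. Its adjoint is $(\K^*h)(z)=\E[h(x)\mid z]$. Two random positions of $z_i$ coincide with probability $1/s$, and otherwise they hold independent entries. Therefore
\begin{equation}\label{eq:KK}
\K\K^*=\Noise_{1/s}.
\end{equation}
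Let $\tau$ be given by Theorem~\ref{thm:moo} for $\rho=1/s$ and $\zeta=q^{-4}$. It depends only on $q$.

\begin{claim}\label{clm:K}
Let $\alpha:\Omega^R\to[0,1]$ and $A=\K\alpha$.
\begin{enumerate}
\item[(i)] $\sum_i\Inf_i(A)\leq1$.
\item[(ii)] If $\E\alpha\leq2^{-15}$ and $\max_i\Inf_i(A)\leq\tau$, then $h=\max\{A-1/32,\,0\}$ satisfies $\E h\leq q^{-2}$.
\end{enumerate}
\end{claim}

\begin{proof}
(i) By~\eqref{eq:KK}, the functions $s^{|\xi|/2}\K^*\chi_\xi$ are orthonormal. Since $\widehat A(\xi)=\langle\alpha,\K^*\chi_\xi\rangle$, Bessel's inequality gives $\sum_\xi s^{|\xi|}|\widehat A(\xi)|^2\leq\|\alpha\|_2^2\leq1$. Now use $|\xi|\leq s^{|\xi|}$.

(ii) Suppose $\eta=\E h>q^{-2}$. All influences of $h$ are at most $\tau$. By~\eqref{eq:KK}, Theorem~\ref{thm:moo} and $2/(1+\rho)\geq2-2\rho$,
\[
\|\K^*h\|_2^2\leq\eta^{2-2/s}+q^{-4}\leq q^{4/s}\eta^2+\eta^2=17\eta^2.
\]
We have $A>1/32$ wherever $h>0$, and $\|\alpha\|_2^2\leq\E\alpha$. Hence
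\[
\eta/32\leq\langle h,A\rangle=\langle\K^*h,\alpha\rangle\leq\sqrt{17\cdot2^{-15}}\;\eta<\eta/32,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ug}]
Take a unique game on $(U,W,E)$ with permutations $\sigma_e$ of $[R]$, whose value is either at least $1-\delta$ or at most $\tau/16$. For a point $y$ of $\Omega^R$ or $\Z_q^R$ and $b\in\Z_q$, let $y+b$ be the result of adding $b$ to every entry. Each $y\in\Omega^R$ is uniquely $\bar y+c(y)$, where $c(y)\in\Z_q$ and the first entry of $\bar y$ is $0$. We write $(z\circ\sigma)_j=z_{\sigma(j)}$.

\step{Construction:} The left vertices are the pairs $(u,\bar y)$. The right vertices are the pairs $(w,x)$ with $x\in\Z_q^R$. Both label sets are $\Z_q$. To draw an arc, pick $e=(u,w)$ and $x$ uniformly, hide $x$ in $z$, and set $y=z\circ\sigma_e$. The arc joins $(u,\bar y)$ to $(w,x)$ and has the constraint $a\mapsto a+c(y)$. We include one arc for each outcome of these choices, so there is a constant number of arcs for each $e$.

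\step{Completeness:} Let $\lambda$ be a labeling of the unique game. Give $(u,\bar y)$ the list of entries of $\bar y_{\lambda(u)}$, and give $(w,x)$ the label $x_{\lambda(w)}$. If $\lambda$ covers $e$, then the list is mapped to the entries of $y_{\lambda(u)}=z_{\lambda(w)}$, which include $x_{\lambda(w)}$. So lists of size at most $s$ cover a $1-\delta$ fraction of the arcs.

\step{Soundness:} Fix a list labeling $(f_1,f_2)$. Let $\alpha_u(y)\in\{0,1\}$ indicate that $0\in f_1(u,\bar y)+c(y)$. Then $b\in f_1(u,\bar y)+c(y)$ if and only if $\alpha_u(y-b)=1$. Averaging over the arcs $e=(u,w)$ that enter $w$, define
\[
\alpha_w(z)=\E_e\,\alpha_u(z\circ\sigma_e),\qquad A_u=\K\alpha_u,\qquad A_w=\K\alpha_w.
\]
Then $A_w(x)=\E_eA_u(x\circ\sigma_e)$. The label $b$ covers an $A_w(x-b)$ fraction of the arcs entering $(w,x)$. Thus
\begin{equation}\label{eq:cov}
\cov(f_1,f_2)\leq\E_w\E_x\max_bA_w(x-b),\qquad\size(f_1)=q\cdot\E_w\E\alpha_w.
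\end{equation}
Call $w$ {\em heavy} if $\E\alpha_w>2^{-15}$, and {\em influential} if $\Inf_i(A_w)>\tau$ for some $i$. By Markov's inequality, a random $w$ is heavy with probability at most $\size(f_1)/(2^{-15}q)$.

To count influential vertices, we label the unique game. Give each influential $w$ a label $i$ with $\Inf_i(A_w)>\tau$. Give each $u$ a random label that equals $j$ with probability at least $\Inf_j(A_u)$, which Claim~\ref{clm:K}(i) allows. By convexity, a random arc entering an influential $w$ is covered with probability at least
\[
\E_e\Inf_{\sigma_e^{-1}(i)}(A_u)\geq\Inf_i(A_w)>\tau.
\]
The value is at most $\tau/16$, so a random $w$ is influential with probability at most $1/16$.

If $w$ is neither heavy nor influential, then Claim~\ref{clm:K}(ii) applies to $\alpha_w$. With $h$ as in the claim,
\[
\E_x\max_bA_w(x-b)\leq\tfrac1{32}+\sum_b\E_xh(x-b)\leq\tfrac1{32}+\tfrac1q\leq\tfrac1{16}.
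\]
By~\eqref{eq:cov}, $\cov(f_1,f_2)\leq\frac1{16}+\frac1{16}+\size(f_1)/(2^{-15}q)$.
\end{proof}

\subsection{Reducing Degree via Random Sparsification}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Take an instance of $\Gap(q,s,g,\delta)$.

\step{Construction:} Make $50m^2\deg(u)$ copies of each $u\in U$, and let $n=50m^2|E|$ be the total number of copies. For each copy $v$ and each $a\in L_1$, create a {\em label variable} $x_{v,a}$.

A random {\em test} is drawn as follows. Pick a random $w\in W$. Independently for $j=1,\ldots,m$, pick a uniform arc $e_j$ entering $w$ and a uniform copy $v_j$ of its tail. The test is
\[
\theta=\bigvee_{b\in L_2}\ \bigwedge_{j=1}^m\ \bigvee_{a\in\pi_{e_j}^{-1}(b)}x_{v_j,a},
\]
where an empty disjunction is false. Each $e_j$ is uniform in $E$, and each $v_j$ is uniform among the $n$ copies.

Draw $M_0=32nq$ independent tests. Discard a test if its $m$ copies are not distinct, or if it shares a copy with more than $3200qm^2$ other drawn tests. For each remaining test $\theta$, create a new variable $y_\theta$ and output the formula $y_\theta\vee\theta$, omitting the terms $b$ that contain an empty disjunction. This formula is read-once, because the $v_j$ are distinct and the sets $\pi_{e_j}^{-1}(b)$ are disjoint for fixed $j$. The length is at most $mq+1$, and the degree is at most $3200qm^2+1$.

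\step{The Number of Discarded Tests:} A test repeats a copy with probability at most $\binom m2/(50m^2)\leq1/100$. The expected number of other tests that share a copy with it is at most $M_0m^2/n=32qm^2$. By Markov's inequality, a test is discarded with probability at most $1/50$ in all. So, with probability at least $9/10$, at most $M_0/5$ tests are discarded.

\step{Completeness:} Let $(f_1,f_2)$ be as in the {\sc Yes} case. Choose $x_{v,a}$ whenever $v$ is a copy of $u$ and $a\in f_1(u)$. This uses at most $sn$ variables. A test is satisfied, with $b=f_2(w)$, if all its $m$ arcs are covered. The expected number of failed tests is therefore at most $M_0m\delta=n/10$. With probability at least $9/10$, at most $n$ tests fail. Adding their variables $y_\theta$ gives $\opt\leq(s+1)n\leq2sn$.

\step{Soundness:} Fix a set $S$ of at most $gn/8$ label variables, and let $S(v)=\{a:x_{v,a}\in S\}$. Let $p(w,b)$ be the probability that $b\in\pi_e(S(v))$, for a uniform arc $e$ entering $w$ and a uniform copy $v$ of its tail. Let $p(w)=\max_bp(w,b)$, and let $f_2(w)$ attain this maximum. Define $f_1$ randomly by setting $f_1(u)=S(v)$ for a uniform copy $v$ of $u$. The expectation of $\size(f_1)$ is $|S|/n\leq g/8$, and that of $\cov(f_1,f_2)$ is $\E_wp(w)$. Averaging the inequality of the {\sc No} case gives $\E_wp(w)\leq1/4$.

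Hence $p(w)\leq1/2$ with probability at least $1/2$. Conditioned on such a $w$, the set $S$ satisfies the test with probability at most
\[
\sum_{b\in L_2}p(w,b)^m\leq q2^{-m}=1/8.
\]
So $S$ fails a random test with probability at least $7/16$. By Hoeffding's inequality, the probability that it fails fewer than $5M_0/16$ of the drawn tests is at most $\exp(-M_0/32)=e^{-nq}$.

There are at most $2^{nq}$ sets $S$. Thus, with probability at least $9/10-(2/e)^{nq}>2/3$, every set of at most $gn/8$ label variables fails at least $5M_0/16-M_0/5>3nq$ of the remaining tests. Each such test needs its own variable $y_\theta$, and $3nq>gn/8$. Therefore $\opt>gn/8=\frac{g}{16s}\cdot2sn$.
\end{proof}

\section{Getting Hardness in Terms of $\dem$}\label{sec:demands}

We now prove Theorem~\ref{thm:few-hard}. Take an instance from Theorem~\ref{thm:raz} with $\binom M2\gamma<\epsilon$. There are $M$ provers, and each pair of them plays its own copy of the game.

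\step{Construction:} A {\em block} is a tuple $\mathbf e=(e_{ij})_{1\leq i<j\leq M}$ of arcs $e_{ij}=(u_{ij},w_{ij})$. There are $n=|E|^{\binom M2}$ blocks. For each block $\mathbf e$ and each tuple $\mathbf a=(a_{ij})_{i<j}$ of labels from $L_1$, create a variable $x_{\mathbf e,\mathbf a}$. In coordinate $ij$, prover $i$ plays the left side and prover $j$ plays the right side. That is, we define
\[
\view_i(\mathbf e)=\big((w_{hi})_{h<i},\,(u_{ij})_{j>i}\big),\qquad
\ans_i(\mathbf e,\mathbf a)=\big((\pi_{e_{hi}}(a_{hi}))_{h<i},\,(a_{ij})_{j>i}\big).
\]
The formula of prover $i$ is
\[
\phi_i=\bigwedge_z\ \bigvee_\beta\ \bigwedge_{\mathbf e:\,\view_i(\mathbf e)=z}\ \ \bigvee_{\mathbf a:\,\ans_i(\mathbf e,\mathbf a)=\beta}x_{\mathbf e,\mathbf a},
\]
where $z$ ranges over the views that occur and $\beta$ over $L_2^{i-1}\times L_1^{M-i}$. The pair $(\mathbf e,\mathbf a)$ determines $z$ and $\beta$, so no variable appears twice. We omit each term $\beta$ that contains an empty disjunction. If some $z$ loses all its terms, then $\phi_i$ is unsatisfiable. By the completeness argument below, the input is then a {\sc No}-instance, and we output a fixed {\sc No}-instance instead.

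\step{Completeness:} Let $(f_1,f_2)$ cover every arc. In each block choose the one variable with $a_{ij}=f_1(u_{ij})$ for all $i<j$. Then $\ans_i(\mathbf e,\mathbf a)$ is the tuple of labels of the vertices in $\view_i(\mathbf e)$, so it depends only on the view. Every $\phi_i$ is satisfied, and $\opt\leq n$.

\step{Soundness:} Suppose the value is at most $\gamma$, and let $S$ satisfy all the formulas. For each $i$ and $z$, fix a term $\beta_i(z)$ that $S$ makes true. For each block $\mathbf e$ and each $i$, the set $S$ contains a variable $x_{\mathbf e,\mathbf a^i}$ with $\ans_i(\mathbf e,\mathbf a^i)=\beta_i(\view_i(\mathbf e))$.

Fix $i<j$. If $\mathbf a^i=\mathbf a^j$, then $\pi_{e_{ij}}$ maps the $ij$-entry of $\beta_i(\view_i(\mathbf e))$ to the $ij$-entry of $\beta_j(\view_j(\mathbf e))$. Fix all coordinates of $\mathbf e$ other than $e_{ij}$. The first of these entries now depends only on $u_{ij}$, and the second only on $w_{ij}$. They form a labeling of the original instance, so $\mathbf a^i=\mathbf a^j$ for at most a $\gamma$ fraction of the blocks.

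The number of distinct tuples among $\mathbf a^1,\ldots,\mathbf a^M$ is at least $M$ minus the number of equal pairs. Summing over the blocks gives $|S|\geq\big(M-\binom M2\gamma\big)n>(M-\epsilon)n$. This proves Theorem~\ref{thm:few-hard}. \qed

\begin{thebibliography}{99}\small
\bibitem{ALMSS98} S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy. Proof verification and the hardness of approximation problems. {\em J. ACM} 45(3), 1998.
\bibitem{AS98} S. Arora and S. Safra. Probabilistic checking of proofs: a new characterization of NP. {\em J. ACM} 45(1), 1998.
\bibitem{AKS11} P. Austrin, S. Khot and M. Safra. Inapproximability of vertex cover and independent set in bounded degree graphs. {\em Theory Comput.} 7, 2011.
\bibitem{CCK08} T. Chakraborty, J. Chuzhoy and S. Khanna. Network design for vertex connectivity. STOC 2008.
\bibitem{CKKRS06} S. Chawla, R. Krauthgamer, R. Kumar, Y. Rabani and D. Sivakumar. On the hardness of approximating multicut and sparsest-cut. {\em Comput. Complexity} 15(2), 2006.
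\bibitem{CLNV14} J. Cheriyan, B. Laekhanukit, G. Naves and A. Vetta. Approximating rooted Steiner networks. {\em ACM Trans. Algorithms} 11(2), 2014.
\bibitem{CK12} J. Chuzhoy and S. Khanna. An $O(k^3\log n)$-approximation algorithm for vertex-connectivity survivable network design. {\em Theory Comput.} 8, 2012.
\bibitem{CMVZ16} J. Chuzhoy, Y. Makarychev, A. Vijayaraghavan and Y. Zhou. Approximation algorithms and hardness of the $k$-route cut problem. {\em ACM Trans. Algorithms} 12(1), 2016.
\bibitem{Fei98} U. Feige. A threshold of $\ln n$ for approximating set cover. {\em J. ACM} 45(4), 1998.
\bibitem{Kho02} S. Khot. On the power of unique 2-prover 1-round games. STOC 2002.
\bibitem{KKMO07} S. Khot, G. Kindler, E. Mossel and R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? {\em SIAM J. Comput.} 37(1), 2007.
\bibitem{KKL04} G. Kortsarz, R. Krauthgamer and J. R. Lee. Hardness of approximation for vertex-connectivity network design problems. {\em SIAM J. Comput.} 33(3), 2004.
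\bibitem{Lae11} B. Laekhanukit. An improved approximation algorithm for the minimum-cost subset $k$-connected subgraph problem. arXiv:1104.3923, 2011.
\bibitem{Lae14} B. Laekhanukit. Parameters of two-prover-one-round game and the hardness of connectivity problems. SODA 2014; arXiv:1212.0752.
\bibitem{LN09} Y. Lando and Z. Nutov. Inapproximability of survivable networks. {\em Theoret. Comput. Sci.} 410, 2009.
\bibitem{LCLZ22} C. Liao, Q. Chen, B. Laekhanukit and Y. Zhang. Almost tight approximation hardness for single-source directed $k$-edge-connectivity. ICALP 2022; arXiv:2202.13088.
\bibitem{Man19} P. Manurangsi. A note on degree vs gap of Min-Rep label cover and improved inapproximability for connectivity problems. {\em Inf. Process. Lett.}, 2019; arXiv:1807.00936.
\bibitem{MNT16} P. Manurangsi, P. Nakkiran and L. Trevisan. Near-optimal UGC-hardness of approximating Max $k$-CSP$_R$. arXiv:1511.06558, 2015.
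\bibitem{MZ24} D. Minzer and K. Z. Zheng. Near optimal alphabet-soundness tradeoff PCPs. STOC 2024; arXiv:2404.07441.
\bibitem{MZ25} D. Minzer and K. Z. Zheng. Near optimal hardness of approximating $k$-CSP. arXiv:2510.23991, 2025.
\bibitem{MOO10} E. Mossel, R. O'Donnell and K. Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. {\em Ann. of Math.} 171(1), 2010.
\bibitem{Nut12} Z. Nutov. Approximating minimum-cost connectivity problems via uncrossable bifamilies. {\em ACM Trans. Algorithms} 9(1), 2012.
\bibitem{OD14} R. O'Donnell. {\em Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{OAI26} OpenAI. The Unique Games Theorem. Preprint, September 2026, \url{https://github.com/openai/math}.
\bibitem{Raz98} R. Raz. A parallel repetition theorem. {\em SIAM J. Comput.} 27(3), 1998.
\end{thebibliography}

\appendix

\section{Rooted $k$-Connectivity on Undirected Graphs}\label{app:rooted}

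The appendices prove Theorem~\ref{thm:reduction}. Fix a read-once cover instance and an integer $k$ as in that theorem, and put $\ell=\lceil\log d\rceil\geq1$.

We use the classical correspondence between read-once formulas and series-parallel networks. The network $H_\phi$ has a source $p_\phi$, a sink $p'_\phi$ and one arc for each variable of $\phi$. A single variable is a single arc, $\wedge$ is series composition, and $\vee$ is parallel composition. By induction, if $\phi(S)=1$ then the arcs of $S$ contain a directed $p_\phi,p'_\phi$-path. If $\phi(S)=0$, they contain no such path even when directions are ignored.

We build an undirected graph $\hatG$. Every edge has cost zero, except for one edge $e_x$ of cost one for each variable $x$.

\step{Base Construction:} For each variable $x$, take two complete binary trees of height $\ell$, with roots $x^0$ and $x^1$, and add the edge $e_x=\{x^0,x^1\}$. At most $d\leq2^\ell$ formulas contain $x$. Give each of them a leaf of its own in each of the two trees.

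For each formula $\phi$, add the vertices of $H_\phi$, but not its arcs. For each arc $x$ of $H_\phi$, join its tail to the leaf of $\phi$ below $x^0$, and join its head to the leaf of $\phi$ below $x^1$.

Let $P_\phi$ be the set of tree vertices on the paths from the leaves of $\phi$ to their roots. Let $B_\phi$ be the set of children of vertices of $P_\phi$ that are not in $P_\phi$. Then
\[
|P_\phi|\leq2N(\ell+1),\qquad|B_\phi|\leq2N\ell.
\]
The set $V_\phi=V(H_\phi)\cup P_\phi$ induces a subdivision of $H_\phi$, in which the arc $x$ has become a path through $e_x$.

\step{Add Root Vertex and Terminals:} Add a root $r$. For each $\phi$, add a terminal $t_\phi$ and the edges $\{r,p_\phi\}$ and $\{p'_\phi,t_\phi\}$. For each vertex $v$ that is a tree vertex or a terminal, add a {\em guard} $v^+$ adjacent to $v$ and to $r$.

\step{Final Construction:} Let $C_\phi$ be the set of terminals $t_\psi$ such that $\psi\neq\phi$ and $\psi$ shares a variable with $\phi$. Define
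\[
Z_\phi=B_\phi\;\cup\;C_\phi\;\cup\;\{v^+:v\in P_\phi\cup\{t_\phi\}\}\;\cup\;Q_\phi.
\]
The first three sets have at most $d+2N(2\ell+1)\leq k-1$ vertices in total. The set $Q_\phi$ consists of new vertices adjacent to $r$, as many as needed to make $|Z_\phi|=k-1$. Join $t_\phi$ to every vertex of $Z_\phi$, without creating parallel edges.

\step{Completeness and Soundness:} For $S\subseteq X$, let $\hatG_S$ consist of all zero-cost edges and the edges $e_x$ with $x\in S$.

\begin{claim}\label{clm:main}
For every formula $\phi$ and every $S\subseteq X$:
\begin{enumerate}
\item[(i)] the neighbors of $t_\phi$ are exactly the $k$ vertices of $Z_\phi\cup\{p'_\phi\}$;
\item[(ii)] if $\phi(S)=0$, then $Z_\phi$ separates $r$ from $t_\phi$ in $\hatG_S$;
\item[(iii)] the maximum number of openly disjoint $r,t_\phi$-paths in $\hatG_S$ is $k-1+\phi(S)$.
\end{enumerate}
\end{claim}

\begin{proof}
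(i) The guard of $t_\phi$ lies in $Z_\phi$. The only other possible neighbor is a terminal $t_\psi$ with $t_\phi\in C_\psi$, and then $t_\psi\in C_\phi$.

(ii) We list the edges that leave $V_\phi$. At the vertices of $H_\phi$ these are only $\{r,p_\phi\}$ and $\{p'_\phi,t_\phi\}$. Now let $v\in P_\phi$ lie in a tree of the variable $x$. If $v$ is a leaf, it belongs to $\phi$, so it is attached to no other network. A neighbor of $v$ outside $V_\phi$ is therefore one of the following:
\begin{itemize}
\item a child of $v$ that is not in $P_\phi$, and so lies in $B_\phi$;
\item the guard $v^+$, which lies in $Z_\phi$;
\item a terminal $t_\psi$ with $v\in B_\psi$. Then $\psi$ contains $x$, and $\psi\neq\phi$ because $B_\phi\cap P_\phi=\emptyset$. So $t_\psi\in C_\phi$.
\end{itemize}
Hence, in $\hatG-Z_\phi$, the only edges leaving $V_\phi$ are $\{r,p_\phi\}$ and $\{p'_\phi,t_\phi\}$. By (i), an $r,t_\phi$-path in $\hatG_S-Z_\phi$ ends with the second of these edges. It must then begin with the first and run from $p_\phi$ to $p'_\phi$ inside $V_\phi$. This gives a $p_\phi,p'_\phi$-path in $H_\phi$ on arcs of $S$, so $\phi(S)=1$.

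(iii) For $z\in B_\phi\cup C_\phi$ take the path $(r,z^+,z,t_\phi)$. Here $z^+\notin Z_\phi$, because $z\notin P_\phi\cup\{t_\phi\}$. For every other $z\in Z_\phi$ take the path $(r,z,t_\phi)$. These $k-1$ paths have cost zero, are openly disjoint and avoid $V_\phi$. If $\phi(S)=1$, a $k$-th path runs through $V_\phi$. The matching upper bounds are (i) and (ii).
\end{proof}

We may assume that a solution contains all zero-cost edges. By Claim~\ref{clm:main}(iii), $\hatG_S$ is feasible exactly when $S$ satisfies all the formulas, and its cost is $|S|$. So the two optima are equal. Note that the hard instances only ask to raise the connectivity of each terminal from $k-1$ to $k$.

\section{Directed Graphs and Survivable Network Design}\label{app:directed}

For directed graphs, replace each zero-cost edge of $\hatG$ by two opposite zero-cost arcs, and direct $e_x$ from $x^0$ to $x^1$. The paths in the proof of Claim~\ref{clm:main}(iii) remain available, since the path in $H_\phi$ can be taken to be directed. No new paths appear. So the claim and the equality of optima still hold.

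For VC-SNDP, use $\hatG$ with requirement $k$ on each pair $(r,t_\phi)$.

\section{Subset $k$-Connectivity}\label{app:subset}

\subsection{Hardness in Terms of $k$}

A reduction from the rooted problem appears in~\cite{Lae11}. We give the short argument for our instance. Replace $r$ in $\hatG$ by a zero-cost clique $\{r_1,\ldots,r_k\}$, and join each $r_i$ to all former neighbors of $r$ at zero cost. The terminals are $r_1$ and all the $t_\phi$.

If $\phi(S)=0$, then $Z_\phi$ separates $t_\phi$ from $r_1$. Suppose instead that $S$ satisfies all the formulas. Then each $t_\phi$ has $k$ openly disjoint paths to $r_1$. It also has $k$ paths that end at distinct clique vertices and share only $t_\phi$.

Consider two terminals $t_\phi$ and $t_\psi$. Delete at most $k-1$ elements, each of which is either a vertex other than $t_\phi,t_\psi$ or the edge $\{t_\phi,t_\psi\}$. Both terminals keep a path to a surviving clique vertex, so they remain connected. By Menger's theorem they are joined by $k$ openly disjoint paths. Hence the optimum is unchanged.

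\subsection{Hardness in Terms of $\dem$}

Let $M=t_1t_2$, where $t_1=\lfloor t/2\rfloor$ and $t_2=\lceil t/2\rceil$. Index the formulas as $\phi_{ij}$ with $i\in[t_1]$ and $j\in[t_2]$, and write $t_{ij}$, $Z_{ij}$, $p'_{ij}$ accordingly. We modify the digraph of Appendix~\ref{app:directed}, using only zero-cost arcs.

\step{Add Source-Sink Pairs:} Delete $r$, and add sources $a_1,\ldots,a_{t_1}$, each with an arc to every former out-neighbor of $r$. Add sinks $b_1,\ldots,b_{t_2}$. For each $i,j$ and each of the $k$ in-neighbors $v$ of $t_{ij}$, add a vertex $v_{ij}$ with arcs $(v,v_{ij})$ and $(v_{ij},b_j)$, and with arcs $(a_{i'},v_{ij})$ for all $i'\neq i$. Call this digraph $D$, and define $D_S$ as before.

We claim that $D_S$ has $t_1k$ openly disjoint $a_i,b_j$-paths if and only if $\phi_{ij}(S)=1$. The vertices $v_{i'j}$ with $i'\neq i$ give $(t_1-1)k$ paths of length two. If $\phi_{ij}(S)=1$, the $k$ paths from $r$ to $t_{ij}$ give $k$ more: start them at $a_i$, and end each with $(v,v_{ij},b_j)$ in place of $(v,t_{ij})$. Conversely, delete $Z_{ij}$ and all $v_{i'j}$ with $i'\neq i$. These are $t_1k-1$ vertices. A remaining $a_i,b_j$-path must pass through $p'_{ij}$, and so it yields an $r,t_{ij}$-path that avoids $Z_{ij}$. By Claim~\ref{clm:main}(ii), $\phi_{ij}(S)=1$.

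\step{Final Construction:} We remove the directions by the method of Lando and Nutov~\cite{LN09}. Let $n=|V(D)|$ and $k'=n+t_1k$. Take two copies $v',v''$ of each vertex $v$, joined by a zero-cost edge. Replace each arc $(u,v)$ by an edge $\{u',v''\}$ of the same cost. Add $k'$ extra vertices to each of the two sides, and make each side a zero-cost clique. The $t$ terminals are the vertices $a_i'$ and $b_j''$.

Two terminals on the same side have $k'$ openly disjoint paths inside their clique. The terminals $a_i'$ and $b_j''$ are not adjacent. A set $Y$ avoiding both separates them exactly when it meets every edge between the sides. A minimal such $Y$ has no extra vertex and contains at least one copy of each $v$. It therefore partitions $V(D)$ into
\[
Y_1=\{v:v'\notin Y\}\ni a_i,\qquad Y_2=\{v:v''\notin Y\}\ni b_j,\qquad Y_0=\{v:v',v''\in Y\},
\]
and $|Y|=n+|Y_0|$. A set of this form meets every edge between the sides if and only if no arc of $D_S$ goes from $Y_1$ to $Y_2$. By Menger's theorem, the connectivity of $a_i'$ and $b_j''$ equals $n$ plus the $a_i,b_j$-connectivity of $D_S$. This is at least $k'$ exactly when $\phi_{ij}(S)=1$. Hence the optimum is unchanged.

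\section{Vertex-Connectivity $k$-Route Cut}\label{app:cut}

Let $\phi^*$ be obtained from $\phi$ by exchanging $\wedge$ and $\vee$. It is read-once on the same variables, and $\phi^*(X\setminus S)=1-\phi(S)$. Build $\hatG$ from the formulas $\phi^*$. Keep cost one on the edges $e_x$, and give every other edge cost $|X|+1$. The pairs are $(r,t_{\phi^*})$, so they share the source $r$.

By Claim~\ref{clm:main}(iii), deleting $\{e_x:x\in S\}$ leaves exactly
\[
k-1+\phi^*(X\setminus S)=k-\phi(S)
\]
openly disjoint $r,t_{\phi^*}$-paths. The deletion is thus feasible if and only if $S$ satisfies every $\phi$. Since $S=X$ is feasible at cost $|X|$, an optimal solution deletes only edges of the form $e_x$. The two optima are equal, and Theorem~\ref{thm:reduction} is proved. \qed

\end{document}
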